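\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
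\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\E}{\mathbb E}

\title[Independence of class groups along progressions]{Independence of class groups along arithmetic progressions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $q$ large and fixed, we compute the odd order mixed moments of the class groups of the quadratic extensions of $\F_q(t)$ with discriminants $D+a_1h,\ldots,D+a_kh$. They are those of independent Cohen--Lenstra random groups. There is no average over $h$, which may be any polynomial of degree less than $\deg D$ with nearly $\deg D$ distinct roots. We also bound the Gowers norms of these class group statistics, with a power saving.
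\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be an odd prime power, let $n$ be odd, and let $\cM_n$ be the set of monic polynomials of degree $n$ in $\F_q[t]$. For squarefree $D\in\cM_n$, write $\Cl(D)$ for the class group of $\F_q[t,\sqrt D]$. If $H$ is a finite abelian group of order prime to $2q$, put
\[
m_q(H):=\#\big((\wedge^2H)[q-1]\big).
\]
Landesman and Levy \cite[Theorem 1.2.1]{LL24a} proved that, once $q$ is large in terms of $H$, the average of $\#\Surj(\Cl(D),H)$ tends to $m_q(H)$ as $n\to\infty$. This is the value predicted by the Cohen--Lenstra heuristics, corrected for roots of unity.

No algebraic relation is expected between the class groups of two discriminants which differ by an additive shift, so these groups ought to be statistically independent. Our main result confirms this at the level of moments, for progressions of any length whose common difference has many distinct roots.

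\begin{theorem}\label{thm:main}
Let $H_1,\ldots,H_k$ be finite abelian groups of odd order. There are $\delta>0$ and $q_0$, depending only on these groups, with the following property. Let $q>q_0$ be prime to $2\prod_i\#H_i$, and let $a_1,\ldots,a_k\in\F_q$ be distinct. For every odd $n$, and every nonzero $h\in\F_q[t]$ of degree less than $n$ with at least $(1-\delta)n$ distinct roots in $\Fb_q$,
\[
\E_{D}\ \prod_{i=1}^k\#\Surj\big(\Cl(D+a_ih),H_i\big)=\prod_{i=1}^km_q(H_i)+O(q^{-\delta n}).
\]
The average is over those $D\in\cM_n$ for which every $D+a_ih$ is squarefree. The implied constant depends only on $q$ and the $H_i$.
\end{theorem}

For instance, the theorem applies to $D,D+h,\ldots,D+(k-1)h$ for every squarefree $h$ of degree $n-1$, provided the characteristic is at least $k$. For an odd prime $\ell$ and a finite abelian $\ell$-group $A$, let $\mu(A):=(\#\Aut A)^{-1}\prod_{j\geq1}(1-\ell^{-j})$ be the Cohen--Lenstra probability of $A$.

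\begin{corollary}\label{cor:distribution}
Fix an odd prime $\ell$, finite abelian $\ell$-groups $A_1,\ldots,A_k$, and $\epsilon>0$. There are $\delta>0$ and $q_0$ such that the following holds for odd $q>q_0$ with $\ell\nmid q(q-1)$ and all sufficiently large odd $n$. For $a_i$ and $h$ as in Theorem~\ref{thm:main},
\[
\Big|\operatorname{Prob}_D\big(\Cl(D+a_ih)[\ell^\infty]\simeq A_i\text{ for all }i\big)-\prod_{i=1}^k\mu(A_i)\Big|<\epsilon .
\]
\end{corollary}

In particular, any prescribed sequence of $\ell$-class groups occurs along such a progression for a positive proportion of $D$, once $q$ is large. On the way to Theorem~\ref{thm:main}, we treat linear patterns in several variables. Let $V_n$ be the space of polynomials of degree less than $n$.

\begin{theorem}\label{thm:linear}
Let $H_1,\ldots,H_k$ be finite abelian groups of odd order. There are $\delta>0$ and $q_0$, depending only on these groups, with the following property. Let $q>q_0$ be prime to $2\prod_i\#H_i$, and let $L_1,\ldots,L_k$ be nonzero, pairwise non-proportional linear forms in $d$ variables over $\F_q$. For odd $n$ and any $f_1,\ldots,f_k\in\cM_n$,
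\[
\E_{x}\ \prod_{i=1}^k\#\Surj\big(\Cl(f_i+L_i(x)),H_i\big)=\prod_{i=1}^km_q(H_i)+O(q^{-\delta n}),
\]
where $x$ runs over the elements of $V_n^d$ making every $f_i+L_i(x)$ squarefree.
\end{theorem}

This is a counterpart, for class groups, of the asymptotics for linear equations in primes studied by Green and Tao \cite{GT10}. It follows from Theorem~\ref{thm:gowers}, which bounds Gowers norms of every order.

\begin{remark}
For a single discriminant, the moments were found in the limit $q\to\infty$ by Achter \cite{Ach08}. Ellenberg, Venkatesh and Westerland \cite{EVW16} found them when first $n$ and then $q$ tends to infinity, and \cite{LL24a} treats fixed $q$. Ellenberg and Shusterman \cite{ES26} weight counts of extensions by arithmetic functions of their own conductors.

The work we know on additively related discriminants concerns existence. Iizuka \cite{Iiz18} conjectured that there are arbitrarily long runs $\mathbb Q(\sqrt d),\ldots,\mathbb Q(\sqrt{d+k})$ with all class numbers divisible by a given prime. See \cite{KP20} for pairs, and \cite[\S2]{KM21} for the variant with arithmetic progressions. Xu and Zhu \cite{XZ26} prove independence of $4$-ranks for multiplicatively related discriminants. We know of no earlier asymptotic for a mixed odd order moment at an individual additive shift over a fixed global field, even when $k=2$ and $H_1=H_2=\Z/3\Z$.
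\end{remark}

\begin{remark}
Our results have two limitations. First, $h$ must grow with $n$. We do not treat a fixed shift such as $h=1$, which would be the literal analog of Iizuka's setting. Second, as in \cite{LL24a}, the threshold $q_0$ depends on the groups. So for a given $q$ we obtain only finitely many mixed moments, and this is why Corollary~\ref{cor:distribution} involves an $\epsilon$.
\end{remark}

\subsection{Proof outline}

Let $F_H$ be $\#\Surj(\Cl(-),H)$ minus its expected value. It is the trace function of a local system on configuration space, coming from a Hurwitz space for $H\rtimes\Z/2\Z$. A product of shifts of $F_H$ no longer comes from a Hurwitz space, so the known stability theorems do not apply to it. We use stable homology for one factor only, and the other factors enter only through a local property. Namely, near a degenerate polynomial the local system depends only on the clusters of colliding roots, and each cluster may be moved by its own M\"obius transformation (Lemma~\ref{lem:local}).

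We first prove that $F_H$ has cancellation in residue classes whose modulus has degree a small multiple of $n$. The tame part of the modulus is handled by the stable homology computation of \cite{LL25}. The wild part is handled by rescaling a local coordinate at each point of the modulus.

Next, we show that a product of shifts of $F_H$ can have large Fourier coefficients only on a small set of frequencies, and that this set does not depend on the shifts. This bounds each Gowers norm by the previous one, and gives Theorem~\ref{thm:linear}. The passage between Gowers norms is a simple instance of the degree lowering of Peluse and Prendiville \cite{PP24}.

At this point we know that the correlation in Theorem~\ref{thm:main} is correct in mean square over $h$, over every extension of $\F_q$. Finally, we show that the high degree cohomology governing it forms a local system as the roots of $h$ move. Its weights are then controlled by the mean square, which gives the result for each $h$.

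Bounding cohomology through the support of vanishing cycles is a method we take from Sawin \cite{Saw21}. Local trivializations by polynomial translations, related to those below, appear in work of Sawin and Shusterman \cite{SS25}.

\subsection{Outline of paper}

Section~\ref{sec:notation} sets up the sheaves and bounds their Betti numbers. Section~\ref{sec:local} contains the local triviality statement. The topology is in Section~\ref{sec:topology}, and is applied to residue classes in Section~\ref{sec:progressions}. We bound the Gowers norms in Section~\ref{sec:gowers}, and prove the results stated above in Section~\ref{sec:correlations}.

\section{Notation for class group sheaves}\label{sec:notation}

\begin{notation}\label{not:poly}
Write $\Fb:=\Fb_q$. We identify polynomials of degree at most $n$ with binary forms of degree $n$, that is, with $H^0(\PP^1,\cO(n))$. Then $V_n$ consists of the forms vanishing at $\infty$. We regard $V_n$ and $\cM_n$ also as affine spaces. Let $P_n\simeq\PP^n$ be the space of effective divisors of degree $n$ on $\PP^1$. The reduced divisors avoiding $\infty$ form the open subscheme $\Conf_n$ of monic squarefree polynomials, and $\PConf_n$ is its ordered cover.

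A point in the support of $D\in P_n(\Fb)$ is \emph{special} if it has multiplicity at least $2$ or equals $\infty$. Let $e(D)$ be the total multiplicity of the special points. Then $D$ has at most $n-e(D)/2$ distinct finite points, so
\begin{equation}\label{eq:dimension}
\{D\in P_n:e(D)>r\}\ \text{ is closed of dimension at most }n-r/2.
\end{equation}
\end{notation}

\begin{notation}\label{not:sheaf}
Sheaves have coefficients in $\Lambda:=\overline{\mathbb Q}_2$, which we identify with $\mathbb C$. Let $\psi$ be a nontrivial additive character of $\F_q$, with Artin--Schreier sheaf $\cL_\psi$. From now on $n$ is odd, the groups $H$ and $H_i$ are abelian of odd order, and $q$ is odd and prime to their orders.

Let $\cJ\to\Conf_n$ be the Jacobian of $y^2=D(t)$. Injections $H\to\cJ$ form a finite \'etale cover of $\Conf_n$ over $\Z[1/(2\#H)]$. Let $\cW_H$ be the pushforward of $\Lambda$ along this cover. Since $\Cl(D)=\cJ_D(\F_q)$, duality of finite abelian groups shows that the trace function of $\cW_H$ is $\#\Surj(\Cl(D),H)$.

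Over $\F_q$, the sheaf $\cW_H$ is the direct sum of its geometric invariants and a canonical complement $\cW_H^0$. The trace function of $\cW_H^0$ is
\[
F_H(D):=\#\Surj(\Cl(D),H)-b_H(n,q),
\]
where the integer $b_H(n,q)$ counts the geometric components of the cover fixed by Frobenius. We put $F_H(D)=0$ when $D$ is not squarefree. Both $|F_H|$ and $b_H(n,q)$ are at most $(\#H)^n$.

Given $H_1,\ldots,H_k$, the symbol $\cG_i$ stands for either $\cW^0_{H_i}$ or the constant sheaf on $\Conf_n$, extended by zero to $P_n$. Its trace function $G_i$ is thus $F_{H_i}$ or the indicator of squarefree polynomials.
\end{notation}

\begin{notation}\label{not:negligible}
The letters $C,\delta,n_0$ denote positive constants which may change from line to line. They depend only on the groups involved and on the number of factors, and \emph{never on $q$}. A quantity is \emph{negligible} if its absolute value is at most $C^nq^{-\delta n}$ for all $n\geq n_0$ and all $q$.
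\end{notation}

\begin{remark}\label{rem:tame}
We use two standard consequences of the Fulton--MacPherson compactification \cite{FM94}. Over the Witt vectors $W(\Fb)$, the ordered configuration space of $\A^1$ minus finitely many disjoint sections is the complement of a relative normal crossings divisor in a smooth proper scheme. By Abhyankar's lemma, all its finite \'etale covers are tame along the boundary. This has the following consequences.
\begin{enumerate}
\item The pullback of $\cW_H$ along any map from a smooth $\Fb$-variety to $\PConf_n$ is tame along every boundary divisor; see \cite{KS10}.
\item A lisse sheaf with finite monodromy on such a configuration space, ordered or not, has the same cohomology over $\Fb$ as over $\mathbb C$; see \cite[Expos\'e XIII]{SGA1} and \cite[Proposition 7.7]{EVW16}.
\end{enumerate}
We do not assert tameness on the unordered space.
\end{remark}

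The next lemma supplies all the Betti number bounds we need.

\begin{lemma}\label{lem:betti}
Let $B$ be an affine space over $\Fb$ of dimension at most $n$, with affine linear maps $D_1,\ldots,D_k:B\to\cM_n$ and affine linear functions $\alpha,y_1,\ldots,y_f$, where $f\leq n$. Let $U\subset B$ be the open set on which all $D_i$ are squarefree and all $y_j$ are nonzero. Let $\chi$ be a tensor product of finite order Kummer sheaves in the $y_j$. Then
\[
\sum_r\dim H^r_c\Big(U,\ \bigotimes_iD_i^*\cG_i\otimes\cL_\psi(\alpha)\otimes\chi\Big)\leq C^n.
\]
\end{lemma}

\begin{proof}
The sheaf $\bigotimes_iD_i^*\cG_i$ is a summand of $\pi_*\Lambda$, where $\pi:Y\to U$ is a fiber product of boundedly many pullbacks of torsion schemes $\cJ[e]$, with $e$ bounded. So we may replace it by $\pi_*\Lambda$.

Suppose first that $\chi$ is trivial. By \cite[Theorem 12]{Kat01}, a closed subscheme of $\A^N$ defined by $N'$ equations of degree at most $2$, with coefficients in $\cL_\psi$ of a linear function, has compactly supported Betti sum at most $C_0^{N+N'}$, with $C_0$ absolute. It therefore suffices to divide $Y$ into $n^{O(1)}$ locally closed pieces, each universally homeomorphic to such a scheme with $N,N'=O(n)$.

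The set $U$ has this form. Indeed, we adjoin the inverses of the $y_j$, and the unique polynomials $a,b$ with $aD_i+b\,\partial_tD_i=1$, $\deg a<n-1$ and $\deg b<n$.

A geometric point of $\cJ_D$ is the class of a unique ideal $\mathfrak a=(u,y-v)$, where $u$ is monic of degree $m\leq(n-1)/2$, $\deg v<m$, and $v^2-D=uw$. The locus with a given $m$ is locally closed. The scheme of triples $(u,v,w)$ maps to it by a universal homeomorphism, namely a restriction of the proper Abel--Jacobi map.

To cut out $\cJ[e]$, consider functions $\beta_0,\ldots,\beta_e$ on the affine curve, with pole order at most $em$ for $\beta_0$ and at most $en$ for the others, subject to
\[
\beta_j\cdot(y-v)=u\beta_{j+1}\qquad(0\leq j<e).
\]
A nonzero solution amounts to a nonzero $\beta_0$ with $\beta_0\mathfrak a^e\subset(u^e)$. Comparing colengths, $\beta_0$ has pole order exactly $em$ and the inclusion is an equality. So the solutions form a line if $\mathfrak a^e$ is principal, and vanish otherwise. The projectivized solution scheme is proper over the space of triples, and hence universally homeomorphic to the $e$-torsion locus. It lies in the chart where $\beta_0$ has leading coefficient $1$. All the equations above have degree at most $2$ in $O(n)$ coefficients, which settles the case of trivial $\chi$.

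In general, $\chi$ has order prime to $q$, so twisting by it does not change Euler characteristics \cite[Th\'eor\`eme 2.1]{Ill81}. By the first case, the Euler characteristic of our sheaf, and so of its dual, on any affine linear section of $U$ is at most $C^n$ in absolute value. On the affine variety $U$, ordinary cohomology vanishes above degree $\dim U$. Below that degree it injects into the cohomology of a general hyperplane section \cite[Corollary 3.4.1]{Kat93}. Thus the Betti sum of $U$ is at most $C^n$ plus twice that of the section. Induction on the dimension and Poincar\'e duality finish the proof.
\end{proof}

We will repeatedly combine this with the trace formula and Deligne's theorem \cite{Del80}. If the data of Lemma~\ref{lem:betti} are defined over $\F_q$, the degrees $r\leq r_0$ contribute at most $C^nq^{r_0/2}$ to the corresponding sum over $U(\F_q)$.

\section{Local triviality near degenerate polynomials}\label{sec:local}

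This section provides the tool used to move polynomials in families. Lemma~\ref{lem:local} says which motions leave our sheaves unchanged, and Lemma~\ref{lem:lisse} converts such motions into a statement on cohomology.

\subsection{Moving the clusters}

Let $A$ be a henselian local $\Fb$-algebra with residue field $\Fb$. A lift $\cD\in P_n(A)$ of $D\in P_n(\Fb)$ decomposes uniquely as $\sum_p\cD_p$, where $\cD_p$ lifts the part of $D$ supported at $p$. We call $\cD_p$ the \emph{cluster} of $\cD$ at $p$.

\begin{lemma}\label{lem:local}
Let $\cD,\cD'\in P_n(A)$ be lifts of $D$. Suppose that for each special point $p$ of $D$ there is $\gamma_p\in\PGL_2(A)$, reducing to the identity, with $\cD'_p=\gamma_p\cD_p$. If $\infty$ is special, suppose that $\gamma_\infty$ fixes $\infty$. Then $\cD^*\cG_i\simeq\cD'^*\cG_i$, by an isomorphism induced by one of finite \'etale covers.
\end{lemma}

\begin{proof}
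Let $e_p$ be the multiplicity of $D$ at $p$. Let $B$ be the henselization of $\prod_{p\text{ special}}P_{e_p}$ at $(e_p\,p)_p$, and let $B^\circ$ be the open set where the divisors are reduced and avoid $\infty$. Let $T$ be the smooth variety parameterizing elements $\gamma_p\in\PGL_2$, with $\gamma_\infty$ fixing $\infty$, together with a divisor $R$ of degree $n-e(D)$. Its base point consists of the identity elements and the nonspecial part of $D$. Let $B'$ be the henselization of $B\times T$ at the resulting point, with projection $\pi:B'\to B$ and section $\sigma:B\to B'$.

Define $\nu:B'\to P_n$ by $((W_p),(\gamma_p),R)\mapsto\sum\gamma_pW_p+R$. Then $\nu^{-1}(\Conf_n)$ equals $B'^\circ:=\pi^{-1}(B^\circ)$. Both $\cD$ and $\cD'$ factor through $\nu$, with the same projection to $B$. Let $Y\to\Conf_n$ be the torsor under the finite monodromy group of $\cW_{H_i}$. It suffices to show that $\nu^*Y$ is pulled back from $B^\circ$. Equivalently, we need a section of the finite \'etale $B'^\circ$-scheme
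\[
I:=\operatorname{Isom}(\nu^*Y,\pi^*\sigma^*\nu^*Y).
\]
It has a tautological section over $\sigma(B^\circ)$, which we will extend.

Let $\widetilde B\to B$ be the proper map obtained from the Fulton--MacPherson compactifications of the $\PConf_{e_p}$, and put $\widetilde B':=\widetilde B\times_BB'$. The preimages $\widetilde B^\circ$ and $\widetilde B'^\circ$ are Galois \'etale covers of $B^\circ$ and $B'^\circ$, and their complements have normal crossings.

The schemes $\widetilde B$ and $\widetilde B'$ have the same closed fiber. Henselize both at a closed point of it and remove the boundary. By Abhyankar's lemma, $\sigma$ induces an isomorphism between the resulting tame fundamental groups. By Remark~\ref{rem:tame}(1), $I$ is tame there, so its sections over these two punctured neighborhoods correspond bijectively. Hence the pushforwards of the sheaf of sets $I$ from $\widetilde B'^\circ$ and from $\widetilde B^\circ$ have the same restriction to the closed fiber. Proper base change in degree $0$ now gives a bijection
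\[
\sigma^*:\Gamma(\widetilde B'^\circ,I)\to\Gamma(\widetilde B^\circ,I).
\]
The unique extension of the tautological section is Galois invariant, so it descends to $B'^\circ$.
\end{proof}

\subsection{Cohomology in families}

Let $N$ and $T$ be smooth varieties over $\Fb$. We call a sheaf on $N\times T$ \emph{trivial along $T$} at a closed point $(x,t)$ if, on an \'etale neighborhood, it is pulled back from $N$ by a map which restricts to the identity on $N\times\{t\}$. This map and the projection to $T$ together form an \'etale map at $(x,t)$. So the sheaf is universally locally acyclic over $T$ near that point.

\begin{lemma}\label{lem:lisse}
Let $\cF$ be a constructible sheaf on $\PP^d\times T$, and let $Z\subset\PP^d\times T$ be closed, with fibers over $T$ of dimension at most $z$. Suppose the pullback of $\cF$ to $(\A^{d+1}-0)\times T$ is trivial along $T$ at each closed point not lying over $Z$. Then $R^i\mathrm{pr}_{T*}\cF$ is lisse for $i>d+z+1$.
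\end{lemma}

\begin{proof}
Local acyclicity descends along smooth surjections, so $\cF$ is universally locally acyclic outside $Z$. After base change to any trait mapping to $T$, the vanishing cycles $\Phi$ are therefore supported in dimension at most $z$.

A sheaf on $\PP^d$, shifted by $d$, lies in ${}^pD^{\leq0}$. Nearby cycles preserve this condition \cite[4.4.2]{BBD82}, so $\Phi[d]\in{}^pD^{\leq0}$. Thus $\mathcal H^j(\Phi)$ has support of dimension at most $\min(z,d-j)$, and $H^i(\PP^d,\Phi)=0$ for $i>d+z$. All specialization maps of $R^i\mathrm{pr}_{T*}\cF$ are then bijective for $i>d+z+1$.
\end{proof}

\section{Homology of Hurwitz spaces with fixed points}\label{sec:topology}

In this section we work over $\mathbb C$. The result needed later is Proposition~\ref{prop:topology}, in which some branch points are held fixed and the coefficients are twisted by a character. It is essential that the range is independent of both.

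\begin{notation}\label{not:hurwitz}
Let $G:=H\rtimes\Z/2\Z$, with $\Z/2\Z$ acting by inversion. Let $c$ be its class of involutions and put $e:=\#G$. The braid group $B_n$ acts on the set $\Omega$ of tuples in $c^n$ which generate $G$. The local system $\cW_H$ is the permutation representation on $\Omega$ modulo conjugation by $H$ \cite[\S8]{EVW16}. So $\cW_H^0$ is a summand of the complement of the $B_n$-invariants in $\Lambda[\Omega]$.

Let $S\subset\mathbb C$ be a set of $f\leq n/10$ points and let $E\subset S$. Put $n':=n-\#E$ and $X:=\Conf_{n'}(\mathbb C-S)$. We pull local systems back to $X$ along the map $X\to\Conf_n$ which adjoins $E$. The total winding numbers around the points of $S$ define a homomorphism $\pi_1(X)\to\Z^S$. Let $\chi=(\chi_s)_{s\in S}$ be a finite order character of $\Z^S$.
\end{notation}

\begin{proposition}\label{prop:topology}
There are $\delta$ and $n_0$, depending only on $H$, such that
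\[
H_i(X,\cW_H^0\otimes\chi)=0\qquad\text{for }n\geq n_0\text{ and }i\leq\delta n.
\]
\end{proposition}

For $S=\emptyset$ this is the stable homology theorem of \cite{LL24a}, which has a chain level proof in \cite{LL24b} when $H$ has prime order. Punctured surfaces are studied in \cite{LL25} under the name of Hurwitz modules. We will derive the uniform statement above from the result of that paper on racks. The proof is completed in \S\ref{sss:proof-topology}.

\subsection{Characters of large order}

\begin{lemma}\label{lem:large-order}
If $\chi_s^e\neq1$ for some $s$, then $H_i(X,\Lambda[\Omega]\otimes\chi)=0$ for $n'>2i$.
\end{lemma}

\begin{proof}
Turn the puncture $s$ into a boundary circle of the surface $\Sigma=\mathbb C-S$. Let $J_b$ be the braid in which $b-1$ points rest in a collar of this circle while one more point travels once around the collar. On $\Omega$ it acts as a ratio of two commuting Dehn twists, each with trivial $e$th power. So $J_b-1$ is invertible on $\Lambda[\Omega]\otimes\chi$.

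We show by induction on $N$ that $H_i(B_N(\Sigma),L)=0$ for $N>2i$, whenever $L$ is a representation on which all the $J_b-1$ are invertible. Consider the complex of systems of disjoint arcs from a point of the boundary circle to distinct marked points. It is $(N-2)$-connected \cite[Proposition 7.2]{HW10}. The braid group acts transitively on its $a$-simplices, with stabilizer the group $B_{N-a-1}(\Sigma)$ supported outside a collar containing the arcs. This gives a spectral sequence
\[
E^1_{a,j}=H_j(B_{N-a-1}(\Sigma),L),\qquad a\geq-1,
\]
converging to zero for $a+j\leq N-2$. The restriction of $L$ to each stabilizer satisfies the same hypothesis.

Let $N>2i$. For $r\geq2$, the differential $d^r$ into position $(-1,i)$ has source a subquotient of $H_{i-r+1}(B_{N-r}(\Sigma),L)$, which vanishes by induction. So
\[
d^1:H_i(B_{N-1}(\Sigma),L)\to H_i(B_N(\Sigma),L)
\]
is onto. The element $J_1$ centralizes $B_{N-1}(\Sigma)$. Now $J_1-1$ acts invertibly on the source and by zero on the target, so the target vanishes.
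\end{proof}

\subsection{Characters of bounded order}

Let $\widetilde X\to X$ be the cover with fiber $\Omega\times(\Z/e\Z)^S$. We find its components, and then the homology of each.

\begin{lemma}\label{lem:components}
For $n$ large in terms of $G$, the components of $\widetilde X$ correspond to the sets $O\times(\Z/e\Z)^S$, where $O$ is a $B_n$-orbit in $\Omega$.
\end{lemma}

\begin{proof}
Work in a large disc with a base point on its boundary. Put the moving points in a subdisc adjacent to the base point, and join the base point to $S$ by disjoint arcs outside this subdisc. An element of the fiber consists of a word in $c^{n'}$, labels $g_s\in c$ for $s\in E$, and counters $a_s\in\Z/e\Z$ for $s\in S$.

Some letter $x$ occurs in the word more than $e\,\#c$ times. By braiding, we can form $\#c$ blocks $x^e$ with a further $x$ left over. Each block has trivial product. So carrying it around a loop conjugates its letters by the monodromy of the loop, and changes no other label or counter. The labels outside the block generate $G$. Hence we can arrange that the word contains every element of $c$, without altering any $g_s$ or $a_s$.

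Now carry a single point around $s$, crossing only the arc leading to $s$. This replaces $(g_s,a_s)$ by $(yg_sy^{-1},a_s+1)$, where $y\in c$ is arbitrary because every letter is available. The data at the other points of $S$ are unchanged. Taking $y=g_s$ changes only the counter, and any two elements of $c$ are conjugate by an element of $c$. Alternating these two moves, we can give all $g_s$ and $a_s$ prescribed values while making the word generate $G$.

It remains to compare two elements in one $B_n$-orbit which have the same $g_s$ and $a_s$, and whose words generate $G$. The product of all $n$ labels in the group
\[
\big\langle\, [x]\ (x\in c)\ :\ [x][y][x]^{-1}=[xyx^{-1}]\,\big\rangle
\]
is $B_n$-invariant. Cancelling the fixed labels, the two words have the same product there. Long generating words with the same product in this group are $B_{n'}$-equivalent \cite[Theorem 3.1]{Woo21}.
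\end{proof}

For a finite rack $\mathfrak r$ with components $\mathfrak r_1,\ldots,\mathfrak r_v$, let $\CHur^{\mathfrak r}_{n_1,\ldots,n_v}$ be the Hurwitz space of configurations with $n_j$ labels in $\mathfrak r_j$ whose labels generate $\mathfrak r$. Let $\mathfrak r/\mathfrak r_1$ be the rack of orbits for the action of $\mathfrak r_1$.

\begin{theorem}[{\cite[Theorem 1.4.6]{LL25}}]\label{thm:LL}
There are $I$ and $J$, depending only on $\#\mathfrak r_1$ and on the largest order of an element of $\mathfrak r_1$ as a permutation of $\mathfrak r$, such that the following holds for $n_1>Ii+J$. Let $Z$ be a component of $\CHur^{\mathfrak r}_{n_1,\ldots,n_v}$, lying over the component $Z'$ of $\CHur^{\mathfrak r/\mathfrak r_1}_{n_1,\ldots,n_v}$. Then $H_i(Z,\Z)\to H_i(Z',\Z)$ becomes an isomorphism on inverting the order of the permutation group of $\mathfrak r$ generated by $\mathfrak r_1$.
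\end{theorem}

In this theorem all the points move. To hold those of $S$ fixed, we pass to a sufficiently deep cover of their configuration space.

\begin{lemma}\label{lem:fixed}
There are $I$ and $J$, depending only on $G$, such that $H_i(Z_0,\mathbb Q)\to H_i(X,\mathbb Q)$ is an isomorphism for each component $Z_0$ of $\widetilde X$ whenever $n'>I(i+1)+J$.
\end{lemma}

\begin{proof}
Letting the points of $S$ move extends $\widetilde X\to X$ to a map $\widetilde{\mathcal X}\to\mathcal X$ of fiber bundles over $\PConf_f$. Fix a prime $r\nmid\#G$. A finite index subgroup $\Pi$ of the pure braid group $\pi_1(\PConf_f)$ fixes $Z_0$ and acts trivially on the finite group $H_*(X,Z_0;\F_r)$. Here relative homology refers to the mapping cylinder.

Pure braid groups have the congruence subgroup property \cite{McR12}. That is, there is a finite group $Q$ with generators $(q_s)_{s\in S}$ whose stabilizer under the Hurwitz action lies in $\Pi$. Let $B\to\PConf_f$ be the connected cover defined by this stabilizer. Let $Z'$ be the pullback of $\mathcal X$ to $B$, and let $Z$ be the component of the pullback of $\widetilde{\mathcal X}$ whose fiber is $Z_0$.

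We identify $Z\to Z'$ with a map as in Theorem~\ref{thm:LL}. Let $Q_s$ be the conjugacy class of $q_s$. Put $c_s:=c$ for $s\in E$ and $c_s:=\{1\}$ otherwise, and set
\[
\mathfrak r:=c\ \sqcup\ \coprod_{s\in S}\big(c_s\times\Z/e\Z\times Q_s\big).
\]
The group $G\times\Z/e\Z\times Q$ acts on $\mathfrak r$, by conjugation, translation and conjugation in the respective coordinates. Send $x\in c$ to $(x,1,1_Q)$, and send $(g,a,u)$ in the $s$th piece to $(g,0,u)$. This equivariant map from $\mathfrak r$ to the group makes $\mathfrak r$ a rack.

The first piece $\mathfrak r_1:=c$ acts transitively on each $c_s\times\Z/e\Z$. So the displayed pieces are the components of $\mathfrak r$, the labels of a point of $Z$ generate $\mathfrak r$, and $\mathfrak r/\mathfrak r_1=\{*\}\sqcup\coprod_sQ_s$. Hence $Z$ and $Z'$ are components of $\CHur^{\mathfrak r}_{n',1,\ldots,1}$ and $\CHur^{\mathfrak r/\mathfrak r_1}_{n',1,\ldots,1}$. Moreover, $\mathfrak r_1$ acts through $G\times\Z/e\Z$, whatever $S$ and $Q$ are.

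Theorem~\ref{thm:LL} therefore gives $H_i(Z',Z;\F_r)=0$ for $n'>Ii+J$, with $I$ and $J$ depending only on $G$. In the Serre spectral sequence
\[
H_a\big(B,H_j(X,Z_0;\F_r)\big)\Rightarrow H_{a+j}(Z',Z;\F_r)
\]
the coefficients are constant, so the lowest nonzero $H_j(X,Z_0;\F_r)$ survives. Thus these groups vanish for $n'>Ij+J$. The same then holds with rational coefficients, and the lemma follows.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:topology}}\label{sss:proof-topology}
We have $n'\geq9n/10$. By Lemma~\ref{lem:large-order} we may assume $\chi^e=1$. Then $H_i(X,\Lambda[\Omega]\otimes\chi)$ is an eigenspace for the deck action of $(\Z/e\Z)^S$ on $H_i(\widetilde X,\Lambda)$. By Lemmas~\ref{lem:components} and~\ref{lem:fixed}, in a linear range
\[
H_i(\widetilde X,\Lambda)\simeq H_i(X,\Lambda)\otimes\Lambda[\Omega/B_n],
\]
with trivial deck action. All of this is accounted for by $\chi=1$ and the invariant summand of $\Lambda[\Omega]$. \qed

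\section{Computing sums over residue classes}\label{sec:progressions}

We now return to $\F_q$. If $M$ is an effective divisor on $\PP^1$, we write $D\equiv D_0\bmod M$ when the binary form $D-D_0$ vanishes on $M$. The multiplicity of $M$ at $\infty$ is the number of leading coefficients being prescribed, so this includes short intervals. Our goal is the following estimate, proved in \S\ref{sss:proof-progressions}.

\begin{proposition}\label{prop:progressions}
Let $M$ be an effective divisor over $\F_q$ of degree $m\leq n/20$ which contains $\infty$. For $n\geq n_0$ and $D_0\in\cM_n$,
\[
\Big|\sum_{D\in\cM_n,\ D\equiv D_0\bmod M}F_H(D)\Big|\leq C^nq^{(1-\delta)n+m}.
\]
\end{proposition}

Proposition~\ref{prop:topology} will deal with reduced $M$. Higher multiplicities involve wild ramification, and we remove them by a rigidity argument.

\begin{notation}\label{not:jets}
Let $M=\sum m_s\,s$ be an effective divisor over $\F_q$ of degree at most $n/10$ containing $\infty$, and let $S$ be its set of finite geometric points. Let $E\in\F_q[t]$ be monic and squarefree, with all roots in $S$. Put $n':=n-\deg E$ and $X:=\Conf_{n'}(\A^1-S)$. Let $\cW$ be the pullback of $\cW_H^0$ along $x\mapsto Ex$.

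We use the local coordinates $z_s=t-s$ and $z_\infty=1/t$. The \emph{jet} of a form $x$ of degree $n'$ consists of $x\bmod z_s^{m_s}$ for $s\in S$, together with $z_\infty^{n'}x\bmod z_\infty^{m_\infty}$. Let $\mathbf G$ be the group of invertible jets with value $1$ at $\infty$. Then $\mathbf G=\mathbf T\times\mathbf U$, where $\mathbf T$ is the torus of values on $S$ and $\mathbf U$ is unipotent. Taking jets defines a map $\phi:X\to\mathbf G$.

Let $\tau\in\Gm$ act on jets by the substitutions $z_s\mapsto\tau z_s$. Together with multiplication by $\mathbf G$, this gives a linear action of $\Gamma:=\mathbf G\rtimes\Gm$ on jets. It preserves $\mathbf G$ and the value at $\infty$. Finally, put $j_0:=2n'-n/4+1$.
\end{notation}

\begin{lemma}\label{lem:jets-lisse}
Let $\cA$ be a constructible sheaf on $\mathbf G_{\Fb}$. For $i>j_0$, the higher direct image on $\Gamma$ with stalks $H^i_c(X_{\Fb},\cW\otimes\phi^*\gamma^*\cA)$ is lisse.
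\end{lemma}

\begin{proof}
Extend the sheaf on $X\times\Gamma$ by zero to $P_{n'}\times\Gamma$. For a nonzero form $x_0$ of degree $n'$, let $\Sigma$ consist of the points of $M$ and the multiple roots of $x_0$. Let $e'$ be the total multiplicity of $x_0$ on $\Sigma$. As in \eqref{eq:dimension}, the locus $e'>n/2$ is closed of dimension at most $n'-n/4$. By Lemma~\ref{lem:lisse}, it suffices to prove triviality along $\Gamma$ at $(x_0,\gamma_0)$ when $e'\leq n/2$. After replacing $\cA$ by $\gamma_0^*\cA$, we may take $\gamma_0=1$.

Over the henselization at $(x_0,1)$, write $\gamma=(g,\tau)$. Factor $x=R\prod_{p\in\Sigma}W_p$, where $W_p$ defines the cluster at $p$. For $s$ in $M$, let $\widetilde W_s$ be obtained from $W_s$ by the substitution $z_s\mapsto\tau z_s$. For the other $p\in\Sigma$, let $\widetilde W_p:=W_p$.

Let $w_s(z_s)$ be the local expansion of $W_s$ at $s$. The expansions of $x$ and of $\prod_p\widetilde W_p$ at $s$ have the forms $w_s(z_s)\rho_s(z_s)$ and $w_s(\tau z_s)\widetilde\rho_s(z_s)$, with $\rho_s$ and $\widetilde\rho_s$ units. Since $n'-e'\geq\deg M$, the jet map on forms of degree $n'-e'$ has a linear section. Using it to correct $R$, we obtain a form $\widetilde R$, equal to $R$ when $\gamma=1$, whose expansions satisfy
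\[
\widetilde R\equiv g_s(z_s)\,\rho_s(\tau z_s)/\widetilde\rho_s(z_s)\pmod{z_s^{m_s}}\qquad\text{for all $s$ in $M$}.
\]

Put $\widetilde x:=\widetilde R\prod_p\widetilde W_p$. Its jet is $\gamma$ applied to the jet of $x$, and $\widetilde x$ defines a point of $X$ exactly when $x$ does. At each point of $\Sigma$, the clusters of $E\widetilde x$ and $Ex$ differ by a M\"obius transformation fixing that point. By Lemma~\ref{lem:local}, our sheaf is the pullback of $\cW\otimes\phi^*\cA$, extended by zero, along $(x,\gamma)\mapsto\widetilde x$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\cR$ be a lisse sheaf on $\A^1_{\Fb}$, and for $c\in\Fb^\times$ let $c^*\cR$ be its pullback under multiplication by $c$. If $\dim\Hom(\cR,c^*\cR)\geq\dim\Hom(\cR,\cR)$ for infinitely many $c$, then $\cR$ is constant.
\end{lemma}

\begin{proof}
A nonconstant irreducible lisse sheaf $\rho$ on $\A^1$ has positive Swan conductor at $\infty$. If $c^*\rho\simeq\rho$ with $c$ of order $N$, then $\rho|_{\Gm}$ descends along the $N$th power map, so $N$ divides this conductor. Every element of $\Fb^\times$ has finite order, so $\rho$ has finite stabilizer.

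We may therefore choose $c$ satisfying the inequality such that $\cR$ and $c^*\cR$ share no nonconstant constituent. The image of any map $\cR\to c^*\cR$ then has only constant constituents. It is constant because $H^1(\A^1,\Lambda)=0$. If $\cR_0\subset\cR$ is the largest constant subsheaf, we get $\dim\Hom(\cR,\cR_0)\geq\dim\Hom(\cR,\cR)$. So the identity of $\cR$ factors through $\cR_0$.
\end{proof}

\begin{lemma}\label{lem:unipotent}
For $j>j_0$, the sheaf $R^j\phi_!\cW$ is lisse, and is geometrically constant on every coset of $\mathbf U$.
\end{lemma}

\begin{proof}
For the first claim, apply Lemma~\ref{lem:jets-lisse} to the skyscraper sheaf at the identity and restrict to $\mathbf G\subset\Gamma$.

Fix $a\in\mathbf G(\Fb)$, a point $s$ of $M$, and $1\leq d<m_s$. Let $\iota:\A^1\to\mathbf G$ be the closed embedding $y\mapsto a(1+yz_s^d)$. The element $a\tau a^{-1}\in\Gamma$ preserves this line and acts on it by $y\mapsto\tau^dy$. Put $\cR^b:=\iota^*R^b\phi_!\cW$, and apply Lemma~\ref{lem:jets-lisse} with $\cA=\iota_*(\cR^j)^\vee$ to this one-parameter subgroup.

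The resulting higher direct images on $\Gm$ are the abutment of a Leray spectral sequence of sheaves, in which $E_2^{r,b}$ has stalks
\[
H^r_c\big(\A^1,\cR^b\otimes(\tau^d)^*(\cR^j)^\vee\big).
\]
Since $\cR^{j+1}$ is lisse, $E_2^{0,j+1}=0$. So $E_2^{2,j}$ is a subsheaf of the abutment in degree $j+2$, which is lisse. The stalk of $E_2^{2,j}$ at $\tau=1$ is therefore no larger than its generic stalk. Its stalk at $\tau$ is dual to $\Hom(\cR^j,(\tau^d)^*\cR^j)$, so $\cR^j$ is constant by Lemma~\ref{lem:rigid}.

The product $\prod_{s,d}(1+y_{s,d}z_s^d)$ identifies $\mathbf U$ with an affine space. We have shown that, on any coset, our sheaf is constant on all lines parallel to a coordinate axis. Such a lisse sheaf $\cR$ is constant. Indeed, for the projection $\mathrm{pr}$ forgetting one coordinate, the adjunction map $\cR\to\mathrm{pr}^*R^2\mathrm{pr}_!\cR(1)$ is an isomorphism on stalks, and we may induct on the dimension.
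\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:progressions}}\label{sss:proof-progressions}
In the setting of Notation~\ref{not:jets}, put
\[
N(a):=\sum_{x\in X(\F_q),\ \phi(x)=a}F_H(Ex)\qquad\text{for }a\in\mathbf G(\F_q).
\]
Lemmas~\ref{lem:unipotent} and~\ref{lem:betti} show that $N(a)$ differs from its average over the coset $a\mathbf U(\F_q)$ by at most $C^nq^{j_0/2}$.

By Fourier inversion on $\mathbf T(\F_q)$, this average is at most the maximum of
\[
\Big|\sum_{x\in X(\F_q)}F_H(Ex)\,\chi(\phi(x))\Big|
\]
over the characters $\chi$ of $\mathbf T(\F_q)$. Geometrically, the sheaf attached to $\chi$ is a product of finite order Kummer sheaves in the values $x(s)$. Lift $S$ and these sheaves to $W(\Fb)$. Remark~\ref{rem:tame}(2), in degree $0$, shows that $\cW^0_H$ lifts to its counterpart over $\mathbb C$. The same remark, Proposition~\ref{prop:topology} and Poincar\'e duality then give $H_c^r(X_{\Fb},\cW\otimes\chi)=0$ for $r\geq2n'-\delta n$. By Lemma~\ref{lem:betti}, $q^{-n}N(a)$ is negligible.

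Now let $M$ be as in the proposition, and divide the given class into $q^m$ classes modulo $2M$. Consider one which contains a squarefree polynomial. On it, the product $E$ of the primes of $M$ dividing $D$ is constant, and $D/E$ runs over an invertible class modulo $2M$ minus the finite divisor of $E$. This modulus has the same support as $M$. So the sum over the class is of the form $N(a)$. \qed

\section{Bounding the Gowers norms}\label{sec:gowers}

For a real function $F$ on $V_n(\F_q)$, put $\Delta_yF(x):=F(x)F(x+y)$, and write $\Delta_{\mathbf y}:=\Delta_{y_1}\cdots\Delta_{y_s}$ for $\mathbf y\in V_n^s$. The Gowers norms and Fourier coefficients are given by
\[
\|F\|_{U^s}^{2^s}:=\E_{x,\mathbf y}\Delta_{\mathbf y}F(x),\qquad\widehat F(\alpha):=\E_xF(x)\psi(\alpha(x))\quad(\alpha\in V_n^\vee).
\]
We view $F_H$ as a function on $V_n$ through $x\mapsto t^n+x$. The main result of this section, proved in \S\ref{sss:proof-gowers}, is the following.

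\begin{theorem}\label{thm:gowers}
For every $s\geq1$, the norm $\|F_H\|_{U^s}$ is negligible, with constants depending only on $H$ and $s$.
\end{theorem}

\begin{definition}
Let $1\leq R\leq n$ be an integer. A functional $\alpha\in V_n^\vee$ over $\F_q$ is \emph{$R$-major} if, for some effective divisor $M$ over $\Fb$ of degree at most $R$ containing $\infty$, it kills every form of degree $n$ vanishing on $M$.
\end{definition}

We may enlarge $M$ to have degree exactly $R$. The condition on the form defining $M$ is then linear and defined over $\F_q$, so we may take $M$ rational. It follows that there are at most $q^{2R}$ such $\alpha$, and that for each of them $\alpha(x)$ depends only on $x\bmod M$.

\begin{proposition}\label{prop:minor}
Let $r\geq1$ be an integer with $kr+1\leq n$, and suppose $\alpha$ is not $(kr+1)$-major. For all $f_1,\ldots,f_k\in\cM_n$,
\[
\Big|\E_{x\in V_n}\psi(\alpha(x))\prod_{i=1}^kG_i(f_i+x)\Big|\leq C^nq^{1/2-r/4}.
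\]
\end{proposition}

\begin{proof}
Let $j:V_n\to P$ be the projective closure, with coordinates $(x:\lambda)$. Each $\cD_i:=x+\lambda f_i$ is an isomorphism $P\to P_n$. Put $\cG:=\bigotimes_i\cD_i^*\cG_i$ and $\cF:=j^*\cG\otimes\cL_\psi(\alpha)$.

We claim that the stalk of $Rj_*\cF$ at $(x_0:0)$ vanishes when $e(x_0)\leq r$. We work on the cone over $P$. On an \'etale neighborhood $N$ of $(x_0,0)$, let $W_i$ be a form defining the sum of the clusters of $\cD_i$ at the special points of $x_0$. Let $W$ be the product of all the $W_i$ and a linear form vanishing at $\infty$. It has degree at most $kr+1$. By hypothesis, there is a constant form $u$ of degree $n-\deg W$ such that $\alpha(Wu)$ is a unit near $(x_0,0)$.

Consider the map
\[
b:N\times\A^1\to V_n\times\A^1,\qquad(x,\lambda,v)\mapsto(x+vWu,\lambda),
\]
which is smooth along $v=0$. The form $\cD_i\circ b$ is still divisible by $W_i$, so it has the same special clusters as $\cD_i$. By Lemma~\ref{lem:local}, $b^*\cG$ is locally pulled back from $N$. Replace $v$ by the coordinate $w:=\alpha(x)+v\alpha(Wu)$. Then $b^*\cF$ becomes $\mathrm{pr}_N^*\cG\otimes\cL_\psi(w/\lambda)$ on $\lambda\neq0$.

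The extension by zero of $\cL_\psi(w/\lambda)$ across $\lambda=0$ is universally strongly locally acyclic over the $\lambda$-line \cite[Th\'eor\`eme 1.3.1.2]{Lau87}, and hence over $N$. By \cite[Th.\ finitude, Appendice, 2.10]{SGA45}, $Rj_*$ of our sheaf is the tensor product of this extension by zero with a complex pulled back from $N$. This proves the claim.

Since $j$ is affine, $Rj_*\cF[n]\in{}^pD^{\leq0}$. By the claim and \eqref{eq:dimension}, its restriction to $\lambda=0$ is supported in dimension at most $n-r/2$. So the restriction of $Rj_*\cF$ has no cohomology above degree $2n-r/2$. By Artin vanishing, $H^i(V_n,\cF)=0$ for $i>n$. Therefore $H^i_c(V_n,\cF)=0$ for $i>2n-r/2+1$, and Lemma~\ref{lem:betti} gives the bound.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:gowers}}\label{sss:proof-gowers}
Write $F:=F_H$ and $u_s:=\|F\|_{U^s}^{2^s}$.

If $\alpha$ is $R$-major with $R\leq n/20$, Proposition~\ref{prop:progressions} gives $|\widehat F(\alpha)|\leq C^nq^{2R-\delta n}$. Take $R=\lfloor\eta n\rfloor$ with $\eta$ small, and use Proposition~\ref{prop:minor} for the remaining $\alpha$. We find that $\max_\alpha|\widehat F(\alpha)|$ is negligible. Hence $u_1$ is negligible, and by Parseval's identity so is $u_2=\sum_\alpha|\widehat F(\alpha)|^4$.

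Now let $s\geq1$ and suppose $u_{s+1}\leq C^nq^{-\delta n}$. We have
\[
u_{s+2}=\E_{\mathbf y\in V_n^s}\sum_\alpha\big|\widehat{\Delta_{\mathbf y}F}(\alpha)\big|^4 .
\]
The function $\Delta_{\mathbf y}F$ is a product of $2^s$ shifts of $F$, and is bounded by $C^n$. Take $r=\lfloor\eta n\rfloor$ and $R=2^sr+1$, for a new small $\eta>0$. By Proposition~\ref{prop:minor} and Parseval's identity, the $\alpha$ which are not $R$-major make a negligible contribution.

For any fixed $\alpha$, nonnegativity of the Gowers norms gives
\[
\E_{\mathbf y}\big|\widehat{\Delta_{\mathbf y}F}(\alpha)\big|^2=\E_{z\in V_n}\psi(\alpha(z))\,\|\Delta_zF\|_{U^s}^{2^s}\leq u_{s+1}.
\]
The set of $R$-major functionals does not depend on $\mathbf y$. So they contribute at most $C^nq^{2R}u_{s+1}$, which is negligible once $2^{s+2}\eta<\delta$. \qed

\section{Computing the correlations}\label{sec:correlations}

We now deduce the results of the introduction. Theorem~\ref{thm:linear} follows quickly from the Gowers norm bound. For Theorem~\ref{thm:main} we must also remove the average over $h$.

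\subsection{Linear patterns}

\begin{lemma}\label{lem:patterns}
Let $L_i$ and $f_i$ be as in Theorem~\ref{thm:linear}, and suppose $G_i=F_{H_i}$ for at least one $i$. Then $\E_{x\in V_n^d}\prod_iG_i(f_i+L_i(x))$ is negligible.
\end{lemma}

\begin{proof}
Say $G_1=F_{H_1}$. The case $k=1$ is Theorem~\ref{thm:gowers} with $s=1$. Otherwise, for each $i\geq2$ choose $w_i\in\F_q^d$ with $L_i(w_i)=0$ and $L_1(w_i)=1$. Replace $x$ by $x+\sum_{i\geq2}w_iy_i$ and average over $y_i\in V_n$. The $i$th factor is independent of $y_i$. Applying the Cauchy--Schwarz inequality once for each $i\geq2$ bounds the average by $C^n\|F_{H_1}\|_{U^{k-1}}$, and Theorem~\ref{thm:gowers} applies.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:linear}}\label{sss:proof-linear}
For $q$ large, a negligible quantity is $O(q^{-\delta n})$, after halving $\delta$. In particular the mean of $F_H$ tends to $0$. Comparing with \cite[Theorem 1.2.1]{LL24a}, the integer $b_H(n,q)$ equals $m_q(H)$ for all large $n$.

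Write each factor in the theorem as $F_{H_i}$ plus $b_{H_i}(n,q)$ times the indicator of squarefree polynomials, and expand the product. By Lemma~\ref{lem:patterns}, every term containing some $F_{H_i}$ has negligible mean. The remaining term has mean $\prod_ib_{H_i}(n,q)$ times the probability that all $k$ polynomials are squarefree. Each polynomial is uniformly distributed in $\cM_n$, so this probability is at least $1-k/q$. Dividing by it gives the theorem. \qed

\subsection{Removing the average over the common difference}

\begin{notation}\label{not:stratum}
Fix distinct $a_1,\ldots,a_k\in\F_q$, and integers $d_j\geq0$ with $\sum_jjd_j<n$. Let $T$ be the variety of tuples $(g_j)$ of monic polynomials of degrees $d_j$ with $\prod_jg_j$ squarefree. We identify such a tuple with $h=\prod_jg_j^j$. Then $T$ is smooth and geometrically connected, and $\dim T$ is the number of distinct roots of $h$.

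For a form $f$ of degree $n$, let $\lambda(f)$ be its coefficient of $t^n$. Define $\cD_i:P_n\times T\to P_n$ by $\cD_i(f,h):=f+\lambda(f)a_ih$, and put
\[
\cR^r:=R^r\mathrm{pr}_{T*}\bigotimes_i\cD_i^*\cG_i,\qquad c(h):=\sum_{D\in\cM_n}\prod_iG_i(D+a_ih).
\]
On $T(\F_q)$, the function $c$ is the alternating sum of the trace functions of the $\cR^r$.
\end{notation}

\begin{proposition}\label{prop:moving}
The sheaf $\cR^r$ is lisse for $r>2n-n/(2k)+1$.
\end{proposition}

\begin{proof}
For fixed $h$, each $\cD_i$ is an automorphism of $P_n$. By \eqref{eq:dimension}, the closed locus where $e(\cD_i)>n/k$ for some $i$ has fibers over $T$ of dimension at most $n-n/(2k)$. By Lemma~\ref{lem:lisse}, it suffices to prove triviality along $T$ at a point $(f_0,h_0)$ of the cone outside this locus. We work over the henselization at that point.

For each $p\in\PP^1(\Fb)$, let $W_p$ be the sum of the clusters at $p$ of $\cD_i(f,h_0)$, over those $i$ for which $p$ is a special point of $\cD_i(f_0,h_0)$. Add the section $\infty$ once more to $W_\infty$. These are disjoint relative divisors, of total degree at most $n+1$.

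If $p$ is a finite root of $h_0$, let $\gamma_p$ be the translation taking $p$ to the nearby root of $h$. This makes sense because the roots of the $g_j$ are \'etale over $T$. For all other $p$, including $\infty$, let $\gamma_p$ be the identity. Let $\gamma_p$ act on polynomials by moving their roots. The multiplicities of $h$ and $h_0$ agree, so the rational function
\[
\epsilon_p:=h/\gamma_ph_0
\]
is a unit near $p$. As $h$ and $h_0$ are monic of the same degree, $\epsilon_\infty$ takes the value $1$ at $\infty$.

Forms of degree $n$ surject onto the sections of $\cO(n)$ over any divisor of degree at most $n+1$. Correcting $f$ by means of a linear section of this surjection, we obtain a form $\widetilde f$, equal to $f$ when $h=h_0$, such that
\[
\widetilde f\equiv\epsilon_p\cdot\gamma_pf\pmod{\gamma_pW_p}\qquad\text{for all }p.
\]
The condition at $\infty$ gives $\lambda(\widetilde f)=\lambda(f)$. Consequently
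\[
\cD_i(\widetilde f,h)\equiv\epsilon_p\cdot\gamma_p\cD_i(f,h_0)\pmod{\gamma_pW_p}.
\]
So at each special point $p$, the cluster of $\cD_i(\widetilde f,h)$ is the image under $\gamma_p$ of that of $\cD_i(f,h_0)$.

The map $(f,h)\mapsto(\widetilde f,h)$ is an automorphism of the henselization, since it commutes with the projection to $T$ and is the identity over $h_0$. By Lemma~\ref{lem:local}, it pulls our sheaf back to one which does not depend on $h$. Its inverse gives the required triviality.
\end{proof}

The next lemma is a standard consequence of Deligne's theory of weights. We state it for virtual sheaves, so that cancellation between cohomological degrees causes no difficulty.

\begin{lemma}\label{lem:weights}
Let $T/\F_q$ be smooth and geometrically connected of dimension $d$. Let $\cK=\sum n_\rho[\rho]$ be a finite integer combination of distinct irreducible pure lisse sheaves. If
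\[
\sum_{h\in T(\F_{q^m})}|\tr\cK(h)|^2=O(q^{m(d+w)})\qquad\text{as }m\to\infty,
\]
then every $\rho$ with $n_\rho\neq0$ has weight at most $w$.
\end{lemma}

\begin{proof}
Choose $\rho$ with $n_\rho\neq0$ of the largest weight $w'$, and suppose $w'>w$. By the Cauchy--Schwarz inequality,
\[
A_m:=q^{-md}\sum_{h\in T(\F_{q^m})}\tr\cK(h)\,\tr\rho^\vee(h)\longrightarrow0.
\]
By the trace formula and \cite{Del80}, $A_m=\sum_\nu c_\nu\nu^m+o(1)$. Here $\nu$ runs over distinct complex numbers of modulus $1$, and $c_\nu$ is the multiplicity of $\nu$ as a Frobenius eigenvalue on the geometric coinvariants of the weight $0$ part of $\cK\otimes\rho^\vee$. Tensor products of irreducible representations in characteristic $0$ are semisimple, so $c_1=n_\rho$ by Schur's lemma. The Ces\`aro means of $A_m$ then tend to $n_\rho\neq0$, a contradiction.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main}}
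Rescaling the $a_i$, we may assume $h$ is monic. Let $T$ be the variety of Notation~\ref{not:stratum} which contains $h$. By the expansion in \S\ref{sss:proof-linear}, it suffices to show that $q^{-n}c(h)$ is negligible when $G_i=F_{H_i}$ for at least one $i$.

The $2k$ linear forms $x+a_iy$ and $x'+a_iy$ in the variables $(x,x',y)$ are pairwise non-proportional. We apply Lemma~\ref{lem:patterns} to them over $\F_Q$, where $Q=q^m$. The formation of $\cW_H^0$ commutes with this extension, and the constants do not depend on the field. Writing $c_Q$ for the sum $c$ formed over $\F_Q$, we get $\delta_1>0$ such that
\begin{equation}\label{eq:variance}
\sum_{y\in V_n(\F_Q)}|c_Q(y)|^2\leq C^nQ^{(3-\delta_1)n}
\end{equation}
for all $m$ and all $n\geq n_0$. We may assume $\delta_1\leq1/(4k)$ and $n_0\geq4k$.

Let $\cK$ be the alternating sum of the $\cR^r$ with $r>2n-n/(2k)+1$. By Proposition~\ref{prop:moving} and \cite{Del80}, it is an integer combination of irreducible pure lisse sheaves. By Lemma~\ref{lem:betti}, their total rank is at most $C^n$, and on $T(\F_Q)$ we have
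\begin{equation}\label{eq:truncation}
|c_Q-\tr\cK|\leq C^nQ^{\,n-n/(4k)+1/2}\leq C^nQ^{(1-\delta_1/2)n}.
\end{equation}

The set $T(\F_Q)$ injects into $V_n(\F_Q)$. Keeping $n$ fixed and letting $m\to\infty$, we deduce from \eqref{eq:variance} and \eqref{eq:truncation} that
\[
\sum_{y\in T(\F_Q)}|\tr\cK(y)|^2=O(Q^{(3-\delta_1)n}).
\]
If $h$ has at least $(1-\delta_1/2)n$ distinct roots, then $\dim T\geq(1-\delta_1/2)n$. Lemma~\ref{lem:weights} shows that all weights occurring in $\cK$ are at most $(2-\delta_1/2)n$. Taking $Q=q$ in \eqref{eq:truncation}, we conclude that $|c(h)|\leq C^nq^{(1-\delta_1/4)n}$. \qed

\subsubsection{Proof of Corollary~\ref{cor:distribution}}
Since $\ell\nmid q-1$, we have $m_q(H)=1$ for every $\ell$-group $H$. Suppose the corollary fails. Then there is a sequence of counterexamples in which $\delta\to0$, $q\to\infty$, and $n$ grows as quickly as we like. By Theorem~\ref{thm:main}, we can choose it so that every mixed moment of the random groups $X_i:=\Cl(D+a_ih)[\ell^\infty]$ tends to $1$.

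We show by descending induction on $r$ that, for all finite abelian $\ell$-groups $H_1,\ldots,H_r$,
\[
\E\ \prod_{i\leq r}\#\Surj(X_i,H_i)\prod_{i>r}\mathbf 1_{X_i\simeq A_i}\longrightarrow\prod_{i>r}\mu(A_i).
\]
We have arranged this for $r=k$. Assume it for $r$, and weight the law of $X_r$ by the product of all the other factors. The total mass tends to a positive limit, and after normalization every moment tends to $1$. By \cite[Proposition 8.3]{EVW16}, probability measures on finite abelian $\ell$-groups with this property converge to $\mu$. This gives the statement for $r-1$. The case $r=0$ contradicts the choice of the sequence. \qed

\end{document}
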